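\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{remark}{Remark}

\begin{document}
\title{Sharp boundary inequalities for the simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Comparing the size of a manifold with the size of its boundary is a basic task of quantitative topology. For the simplicial volume, the known general lower bound loses a factor of the order of the dimension, and the optimal constant has been found only in dimension three. We determine it in every dimension $d\ge 8$. Every compact oriented $d$-manifold satisfies $\|W,\partial W\|\ge\|\partial W\|$, with equality if $W$ is connected and has amenable fundamental group. Consequently, the least simplicial volume of a filling of a null-bordant manifold $M$ of dimension at least seven is exactly $\|M\|$. In all dimensions $d\ge3$, we obtain the constant $\frac{2d-3}{2d-2}$. The proof combines $\ell^1$--$\ell^\infty$ duality, gain graphs and an average over the cones of a simplex.
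\end{abstract}

\tableofcontents

\section{Introduction and Background}

The simplicial volume $\|M\|$ of a closed oriented manifold counts, with real weights, how many singular simplices are needed to represent its fundamental class. Gromov \cite{Gromov82} introduced it as a homotopy invariant substitute for the Riemannian volume, and for hyperbolic manifolds the two are proportional \cite{Gromov82,Thurston}. It bounds mapping degrees from above and the size of triangulations from below.

A compact manifold $W$ with boundary has two such invariants, its relative simplicial volume $\|W,\partial W\|$ and the simplicial volume $\|\partial W\|$ of its boundary. How small can the first be when the second is given? Equivalently, how efficiently can a closed manifold be filled? This is the $\ell^1$ version of the quantitative null-cobordism problem. Since a $d$-simplex has $d+1$ facets, the ratio of the two invariants is at least $1/(d+1)$ in dimension $d$. Bucher, Frigerio and Pagliantini \cite{BFP} improved this to $1/(d-1)$ and found the optimal constant $3/4$ for $d=3$. To our knowledge, in higher dimensions it has not even been known whether the optimal constant tends to zero.

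Theorems \ref{thm:sharp} and \ref{thm:fill} show that it does not. For every compact oriented manifold of dimension $d\ge8$,
\begin{equation}\label{eq:main}
\|W,\partial W\|\ \ge\ \|\partial W\|,
\end{equation}
and the constant $1$ cannot be improved. We make no assumption on the map $\pi_1(\partial W)\to\pi_1(W)$, and its kernel is the source of the difficulty. When the kernel is nontrivial, one simplex of $W$ can carry two essential facets in the boundary, and its edges can form loops that are contractible in $W$ but not in $\partial W$. In dimension three, \eqref{eq:main} is actually false.

In detail, we prove the following.
\begin{itemize}
\item For every pair $(X,A)$ and every $d\ge3$, the connecting homomorphism $H_d(X,A)\to H_{d-1}(A)$ has norm at most $\frac{2d-2}{2d-3}$ for the $\ell^1$-seminorms (Proposition \ref{pro:rough}). For $d=3$, this recovers the inequality of \cite{BFP}.
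\item For $d\ge8$, its norm is at most $1$ (Theorem \ref{thm:sharp}).
\item If $M$ is null-bordant and $\dim M\ge7$, then the minimum of $\|W,\partial W\|$ over all fillings $W$ of $M$ equals $\|M\|$, and every simply connected filling attains it (Theorem \ref{thm:fill}).
\end{itemize}
For $4\le d\le7$, we only locate the optimal constant in \eqref{eq:main} between $\frac{2d-3}{2d-2}$ and $1$. The rest of this section recalls the definitions and the earlier work, and sets up the combinatorics of the proofs.

\subsection{Simplicial volume}

All chains and cochains are singular and have real coefficients. A \emph{pair} $(X,A)$ consists of a countable CW complex and a subcomplex, neither of which needs to be connected. Manifolds are smooth, compact and oriented.

For a chain $c=\sum_\sigma c_\sigma\sigma$ and a cochain $f$, we put
\[
\|c\|_1=\sum_\sigma|c_\sigma|,\qquad \|f\|_\infty=\sup_\sigma|f(\sigma)|.
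\]
The coboundary is given by $\delta f(c)=f(\partial c)$. A \emph{relative cycle} is a chain in $X$ whose boundary is a chain in $A$. The $\ell^1$-seminorm of $\beta\in H_d(X,A)$ is
\[
\|\beta\|_1=\inf\{\|c\|_1: c \text{ is a relative cycle representing }\beta\},
\]
and $A=\emptyset$ gives the absolute case. The simplicial volumes $\|M\|$ and $\|W,\partial W\|$ are the seminorms of the fundamental classes. The connecting homomorphism, also written $\partial$, sends $[W,\partial W]$ to $[\partial W]$.

We shall use cocycles that only see the vertices of a simplex.

\begin{defn}
A \emph{vertex $n$-cocycle} on $A$ consists of a function $\varphi:\widetilde{A}_0^{\,n+1}\to\R$ on the universal cover of each component $A_0$ of $A$. It is required to be invariant under the diagonal action of the deck group and to satisfy
\begin{equation}\label{eq:cocycle}
\sum_{i=0}^{n+1}(-1)^i\varphi(x_0,\dots,\widehat{x_i},\dots,x_{n+1})=0 .
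\end{equation}
\end{defn}

Such a $\varphi$ defines a singular cocycle on $A$: we lift a simplex and evaluate $\varphi$ on its vertices.

\subsection{Boundary inequalities and fillings}

A \emph{filling} of a closed manifold $M$ is a manifold $W$ with $\partial W=M$. Gromov \cite{Gromov96} asked how complicated a filling has to be, for several measures of complexity. For the volume $V$ of a metric or a triangulation of bounded geometry, he proposed a linear bound. The bound $O(V^{1+\varepsilon})$ is proved in \cite{CDMW,MW}; see also \cite{Lim}. The number of handles is studied in \cite{MTW}. For the simplicial volume, L\"oh, Moraschini and Raptis \cite{LMR} ask whether certain $3$-manifolds have aspherical fillings of simplicial volume zero, and Capovilla \cite{Capovilla} finds such fillings after passing to finite covers.

On the side of lower bounds, the standard estimate is
\[
\|W,\partial W\|\ge\frac{\|\partial W\|}{d+1},\qquad d=\dim W,
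\]
see for instance \cite[Section 2]{LMR}. The work closest to ours is \cite{BFP}. Besides replacing $d+1$ by $d-1$, it proves
\begin{equation}\label{eq:BFP}
\|W,\partial W\|\ge\frac34\,\|\partial W\|\qquad\text{for } d=3,
\end{equation}
and shows that handlebodies give equality.

Two known ideas enter our argument. First, we prove the lower bounds by summing over all choices of a cone point in a simplex. Gromov \cite{Gromov10} and Meshulam and Wallach \cite{MeshulamWallach} use such an average to estimate the coboundary expansion of a full simplex. In our setting only some of the cones exist, and different cones lead to different points of the universal cover. Second, the matching upper bound is a short consequence of Ivanov's contracting homotopy \cite{Ivanov}. It is an instance of the uniform boundary condition of Matsumoto and Morita \cite{MM}, which is applied to relative simplicial volume in \cite{LLM}. The new contribution of this paper is the lower bound.

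\subsection{A relation between singular simplices and gain graphs}\label{sec:gain}

Let $(X,A)$ be a pair and let $\tau:\Delta^k\to X$ be a singular simplex with vertex set $V=\{0,\dots,k\}$. We say that distinct vertices $u,v\in V$ are \emph{joined} if $\tau$ maps the edge $[u,v]$ into $A$. Each such edge carries a homotopy class of paths in $A$. We thus obtain a gain graph in the sense of Zaslavsky \cite{Zaslavsky}, with gains in the fundamental groupoid of $A$. The gain graph of a face of $\tau$ is the induced subgraph.

\begin{defn}
Let $U\subset V$. We call $U$ \emph{balanced} if any two of its vertices are joined and the loop formed by any three of them is null-homotopic in $A$. A vertex $v\in U$ is a \emph{centre} of $U$ if it is joined to all other vertices of $U$.
\end{defn}

Subsets of balanced sets are balanced. If $\tau$ lies in $A$, then $V$ is balanced.

Suppose that $|U|\ge2$ and that $v$ is a centre of $U$. Choose a point $x_v$ above $\tau(v)$ in the universal cover of its component of $A$. For $u\in U\setminus v$, let $x_u$ be the endpoint of the lift of the edge $[v,u]$ that starts at $x_v$. The tuple
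\[
\ell_{U,v}=(x_u)_{u\in U},
\]
listed in the order of $V$, is well defined up to deck transformations. We call it the \emph{lift of $U$ from $v$}, and we can evaluate vertex cocycles on it. The following properties are immediate.
\begin{enumerate}
\item[(i)] If $v\in U'\subset U$, then $\ell_{U,v}$ restricts to $\ell_{U',v}$.
\item[(ii)] If $v,v'$ are centres of $U$ and $\{v,v',u\}$ is balanced for every $u\in U$, then $\ell_{U,v}=\ell_{U,v'}$.
\end{enumerate}
In particular, all vertices of a balanced set $U$ give the same lift, which we denote by $\ell_U$.

\begin{lemma}\label{lem:two}
Let $P,Q\subset U$ be disjoint, and suppose that $U\setminus P$ and $U\setminus Q$ are balanced. Then all vertices in $U\setminus(P\cup Q)$ are centres of $U$, and they give the same lift of $U$.
\end{lemma}

\begin{proof}
Let $v,v'\in U\setminus(P\cup Q)$ and $u\in U$. The set $\{v,v',u\}$ avoids $P$ or $Q$, so it is balanced. Hence $v$ and $v'$ are centres, and (ii) applies.
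\end{proof}

\begin{lemma}\label{lem:three}
Let $P_1,P_2,P_3\subset U$ be pairwise disjoint, with $P_1\cup P_2\cup P_3\ne U$. If each $U\setminus P_r$ is balanced, then so is $U$.
\end{lemma}

\begin{proof}
Take $v\in U$ outside the three sets. For any $u,u'\in U$, the set $\{v,u,u'\}$ avoids some $P_r$ and is therefore balanced. So all pairs in $U$ are joined, and all triangles through $v$ are null-homotopic in $A$. These triangles generate the fundamental group of the complete graph on $U$, so all other triangles are null-homotopic as well.
\end{proof}

\section{Boundary inequalities for the $\ell^1$-seminorm}

Throughout this section, $(X,A)$ is a pair, $d\ge3$, and $\varphi$ is a vertex $(d-1)$-cocycle on $A$ with $|\varphi|\le1$. An \emph{extension} of $\varphi$ is a $(d-1)$-cochain on $X$ that agrees with $\varphi$ on the simplices of $A$. By duality (Lemma \ref{lem:extension} in Section \ref{sec:duality}), our task is to find an extension whose coboundary is small.

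\subsection{A bound in every dimension}\label{sec:rough}

For a singular $(d-1)$-simplex $\sigma$ of $X$ with vertex set $U$, so that $|U|=d$, we put
\[
b(\sigma)=\begin{cases}\varphi(\ell_U)&\text{if $U$ is balanced},\\ 0&\text{otherwise},\end{cases}
\qquad\qquad
s(\sigma)=\sum_{v\text{ centre of }U}\varphi(\ell_{U,v}).
\]
On the simplices of $A$, we have $b=\varphi$ and $s=d\cdot\varphi$.

To estimate the coboundaries, fix a singular $d$-simplex $\tau$ with vertex set $V=\{0,\dots,d\}$, and let
\[
B=\{i\in V: V\setminus i\text{ is balanced}\}.
\]
If $V$ is balanced, then all lifts that occur are restrictions of $\ell_V$, and \eqref{eq:cocycle} gives $\delta b(\tau)=\delta s(\tau)=0$. Otherwise, Lemma \ref{lem:three} with three singletons shows that
\begin{equation}\label{eq:b}
|\delta b(\tau)|\le|B|\le2 .
\end{equation}
We sort the terms of $\delta s(\tau)$ by their centre:
\begin{equation}\label{eq:T}
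\delta s(\tau)=\sum_{v\in V}T_v,\qquad
T_v=\sum_{\substack{i\ne v\\ v\text{ centre of }V\setminus i}}(-1)^i\varphi(\ell_{V\setminus i,\,v}).
\end{equation}
Although $T_v$ can have $d$ terms, the cocycle identity reduces it to a single one.

\begin{lemma}\label{lem:star}
\begin{enumerate}
\item[(a)] For every $v\in V$, we have $|T_v|\le1$.
\item[(b)] If $P,Q\subset V$ are disjoint and $V\setminus P$, $V\setminus Q$ are balanced, then
\[
\Big|\sum_{v\notin P\cup Q}T_v\Big|\le|P|+|Q| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If there are at least two other vertices that are not joined to $v$, then the sum $T_v$ is empty. If there is exactly one, then the sum has one term. If there is none, then $v$ is a centre of $V$. By (i) and \eqref{eq:cocycle} applied to $\ell_{V,v}$,
\begin{equation}\label{eq:centre}
T_v=-(-1)^v\varphi\big(\ell_{V,v}|_{V\setminus v}\big).
\end{equation}

(b) We may assume that $P\cup Q\neq V$. By Lemma \ref{lem:two}, the vertices outside $P\cup Q$ are centres of $V$ with a common lift $\ell$. Using \eqref{eq:centre} and then \eqref{eq:cocycle} once more, we get
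\[
\sum_{v\notin P\cup Q}T_v=-\sum_{v\notin P\cup Q}(-1)^v\varphi(\ell|_{V\setminus v})
=\sum_{i\in P\cup Q}(-1)^i\varphi(\ell|_{V\setminus i}).\qedhere
\]
\end{proof}

In particular,
\begin{equation}\label{eq:s}
|\delta s(\tau)|\le d+1\ \text{ always},\qquad |\delta s(\tau)|\le4\ \text{ if }|B|=2 .
\end{equation}
For the second bound, take for $P$ and $Q$ the two elements of $B$, and apply (a) to these two vertices.

Thus $s$ does well precisely where $b$ does worst, and a combination of the two already gives a constant that is bounded independently of the dimension.

\begin{pro}\label{pro:rough}
For $d\ge3$ and every $\beta\in H_d(X,A)$,
\[
\|\beta\|_1\ge\frac{2d-3}{2d-2}\,\|\partial\beta\|_1 .
\]
\end{pro}

\begin{proof}
Let $\omega=\frac1{2d-3}$, so that $1-d\omega\ge0$. The cochain $\psi=(1-d\omega)\,b+\omega s$ extends $\varphi$. If $V$ is balanced, then $\delta\psi(\tau)=0$. Otherwise, \eqref{eq:b} and \eqref{eq:s} give
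\[
|\delta\psi(\tau)|\le
\begin{cases}
2(1-d\omega)+4\omega=\frac{2d-2}{2d-3}&\text{if }|B|=2,\\[3pt]
(1-d\omega)+(d+1)\omega=\frac{2d-2}{2d-3}&\text{if }|B|=1,\\[3pt]
(d+1)\omega\le\frac{2d-2}{2d-3}&\text{if }|B|=0.
\end{cases}
\]
Now apply Lemma \ref{lem:extension}.
\end{proof}

\subsection{The sharp bound}

Consider the case $B=\{a\}$ in the last proof. The estimate $(1-d\omega)+(d+1)\omega$ exceeds $1$ for every $\omega>0$, and it would equal $1$ if the term $T_a$ were absent. We therefore introduce a third cochain that cancels this term. For a singular $(d-1)$-simplex $\sigma$ with vertex set $U$, we put
\[
e(\sigma)=\varphi(\ell_{U,a})
\]
if there is exactly one vertex $a\in U$ for which $U\setminus a$ is balanced, and this vertex is a centre of $U$. In all other cases, we put $e(\sigma)=0$. In particular, $e(\sigma)=0$ when $U$ is balanced.

\begin{theorem}\label{thm:sharp}
Let $(X,A)$ be a pair and $d\ge8$. Then, for every $\beta\in H_d(X,A)$,
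\[
\|\beta\|_1\ge\|\partial\beta\|_1 .
\]
In particular, $\|W,\partial W\|\ge\|\partial W\|$ for every manifold $W$ of dimension at least $8$.
\end{theorem}

\begin{proof}
Let
\[
\omega=\frac1{2d-4},\qquad \psi=(1-d\omega)\,b+\omega\,(s-e).
\]
Then $1-d\omega\ge0$, and $\psi$ extends $\varphi$. By Lemma \ref{lem:extension}, it suffices to show that $|\delta\psi(\tau)|\le1$ for every singular $d$-simplex $\tau$. We keep the notation of Section \ref{sec:rough}. If $V$ is balanced, then $\delta\psi(\tau)=0$. So we assume that it is not, and hence that $|B|\le2$.

We record the balanced faces of codimension two in an auxiliary graph $H$ on $V$:
\[
\{i,j\}\text{ is an edge of }H\iff V\setminus\{i,j\}\text{ is balanced}.
\]
A vertex in $B$ is adjacent in $H$ to all other vertices. A vertex $i\notin B$ has degree at most $2$ in $H$, by Lemma \ref{lem:three} applied to $U=V\setminus i$ and three singletons. We call the vertices of degree one \emph{leaves}, and we write $a(i)$ for the neighbour of a leaf $i$. By the definition of $e$,
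\begin{equation}\label{eq:e}
\delta e(\tau)=\sum_{\substack{i\text{ leaf of }H\\ a(i)\text{ centre of }V\setminus i}}(-1)^i\varphi(\ell_{V\setminus i,\,a(i)}).
\end{equation}
So $|\delta e(\tau)|$ is at most the number of leaves. We now estimate
\[
D=\delta s(\tau)-\delta e(\tau)
\]
according to the size of $B$.

\begin{enumerate}
\item[Claim 1] If $|B|=2$, then $|D|\le4$.

Proof: Both elements of $B$ are adjacent in $H$ to all other vertices, so $H$ has no leaves. Hence $D=\delta s(\tau)$, and \eqref{eq:s} applies.

\item[Claim 2] If $|B|=1$, then $|D|\le d$.

Proof: Let $B=\{a\}$. Every vertex $i\ne a$ is adjacent to $a$ in $H$. It is either a leaf with $a(i)=a$, or it has degree $2$. Comparing \eqref{eq:e} with \eqref{eq:T}, we find
\begin{equation}\label{eq:D}
D=\sum_{v\ne a}T_v+\sum_{\substack{i\ne a,\ \deg_H i=2\\ a\text{ centre of }V\setminus i}}(-1)^i\varphi(\ell_{V\setminus i,\,a}).
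\end{equation}
If every edge of $H$ contains $a$, then the second sum is empty, and Lemma \ref{lem:star}(a) gives $|D|\le d$.

Suppose instead that $\{i,j\}$ is an edge of $H$ that avoids $a$. It is the only such edge. Indeed, a second one $\{k,l\}$ could not meet $\{i,j\}$, since the common vertex would have degree at least $3$. Lemma \ref{lem:three}, applied to $\{a\}$, $\{i,j\}$ and $\{k,l\}$, would then show that $V$ is balanced, because $|V|>5$.

So the second sum in \eqref{eq:D} has at most two terms. Moreover, $|T_i|+|T_j|\le2$. By Lemma \ref{lem:star}(b) with $P=\{a\}$ and $Q=\{i,j\}$, the sum of the remaining $T_v$ has absolute value at most $3$. Altogether, $|D|\le7\le d$.

\item[Claim 3] If $B=\emptyset$, then $|D|\le2d-4$.

Proof: All degrees in $H$ are now at most $2$, so the number of leaves is twice the number of components of $H$ that are paths of positive length. Since $|V|>6$ and $V$ is not balanced, Lemma \ref{lem:three} shows that $H$ does not contain three pairwise disjoint edges. Hence $H$ has $0$, $2$ or $4$ leaves.

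If it has at most two, then \eqref{eq:s} gives
\[
|D|\le(d+1)+2\le2d-4 .
\]
If it has four, then it contains two disjoint edges $P$ and $Q$. We apply Lemma \ref{lem:star}(a) to the four vertices of $P\cup Q$ and Lemma \ref{lem:star}(b) to the others. This gives $|\delta s(\tau)|\le8$, and therefore
\[
|D|\le8+4\le2d-4 .
\]
\end{enumerate}

By \eqref{eq:b}, we have $|\delta\psi(\tau)|\le(1-d\omega)|B|+\omega|D|$. In the three cases, the right hand side is at most
\[
2(1-d\omega)+4\omega,\qquad (1-d\omega)+d\omega,\qquad (2d-4)\,\omega,
\]
respectively. Each of these numbers equals $1$.
\end{proof}

\begin{remark}
We add two observations on the argument.
\begin{itemize}
\item The weights in $\psi$ depend only on $d$ and on the gain graph of the simplex. Nothing is used about the fundamental group or the higher homotopy of $X$.
\item The hypothesis $d\ge8$ is needed only for the inequality $12\le2d-4$ at the end of Claim 3. All other steps hold for $d\ge7$.
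\end{itemize}
\end{remark}

\subsection{Background needed for the proof of Theorem \ref{thm:sharp}}\label{sec:duality}

We now justify the passage from cochains to chains. The dual of the $\ell^1$-norm is the $\ell^\infty$-norm. So, for a chain $c$ and a linear subspace $Y$ of chains of the same degree, the Hahn--Banach theorem gives
\begin{equation}\label{eq:HB}
\inf_{y\in Y}\|c+y\|_1=\max\{f(c): \|f\|_\infty\le1,\ f|_Y=0\}.
\end{equation}
We also need the fundamental theorem of Gromov and Ivanov that the bounded cohomology of a connected countable CW complex is isometrically isomorphic to that of its fundamental group $\pi$. The isomorphism pulls homogeneous cocycles on $\pi$ back along an equivariant map from the universal cover to $\pi$, and such pullbacks are vertex cocycles. Applying the theorem to each component, we obtain the following form.

\begin{lemma}[{\cite{Gromov82,Ivanov}; see also \cite[Chapter 5]{Frigerio}}]\label{lem:GI}
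Let $f$ be a singular cocycle on a countable CW complex with $\|f\|_\infty\le1$. For every $\varepsilon>0$, the cocycle $f$ is cohomologous to a vertex cocycle $\varphi$ with $|\varphi|\le1+\varepsilon$.
\end{lemma}

\begin{lemma}\label{lem:extension}
Suppose that every vertex $(d-1)$-cocycle $\varphi$ on $A$ with $|\varphi|\le1$ has an extension $\psi$ with $\|\delta\psi\|_\infty\le K$. Then $\|\partial\beta\|_1\le K\|\beta\|_1$ for all $\beta\in H_d(X,A)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:HB} on $A$, with $Y$ the space of boundaries. Together with Lemma \ref{lem:GI}, it shows that $\|\partial\beta\|_1$ is the supremum of $\varphi(\partial\beta)$ over the vertex cocycles with $|\varphi|\le1$. If $c$ is a relative cycle representing $\beta$, then $\partial c$ lies in $A$, so
\[
\varphi(\partial\beta)=\psi(\partial c)=\delta\psi(c)\le K\|c\|_1 .
\]
Take the supremum over $\varphi$ and the infimum over $c$.
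\end{proof}

\section{Minimal fillings for the simplicial volume}

In this section, we show that Theorem \ref{thm:sharp} is optimal, and that it is so for each individual boundary. The input is Ivanov's theorem that the augmented complex of bounded cochains of a simply connected space has a contracting homotopy of norm at most one.

\begin{lemma}[{\cite{Ivanov}; see also \cite[Chapter 5]{Frigerio}}]\label{lem:Ivanov}
On a simply connected countable CW complex, every bounded cocycle $f$ of positive degree is the coboundary of a cochain $g$ with $\|g\|_\infty\le\|f\|_\infty$.
\end{lemma}

\begin{pro}\label{pro:upper}
Let $(X,A)$ be a pair such that $X$ is connected and $\pi_1(X)$ is amenable, and let $d\ge1$. For every $d$-chain $c$ of $X$,
\begin{equation}\label{eq:chain}
\inf_{y\in C_{d+1}(X)}\|c+\partial y\|_1\le\|\partial c\|_1 .
\end{equation}
Consequently, $\|\beta\|_1\le\|\partial\beta\|_1$ for all $\beta\in H_d(X,A)$.
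\end{pro}

\begin{proof}
By \eqref{eq:HB}, the left hand side of \eqref{eq:chain} equals $f(c)$ for a cocycle $f$ on $X$ with $\|f\|_\infty\le1$. By Lemma \ref{lem:Ivanov}, the pullback of $f$ to the universal cover has a primitive $\tilde g$ with $\|\tilde g\|_\infty\le1$. Let $m$ be a right invariant mean on $\pi_1(X)$ and put
\[
g(\sigma)=m\big(\gamma\mapsto\tilde g(\gamma\tilde\sigma)\big),
\]
where $\tilde\sigma$ is any lift of $\sigma$. This is a well-defined cochain on $X$ with $\delta g=f$ and $\|g\|_\infty\le1$. Hence $f(c)=g(\partial c)\le\|\partial c\|_1$.

For the last assertion, let $z$ be any cycle in $A$ that represents $\partial\beta$. After adding a chain of $A$ to a representative $c$ of $\beta$, we may assume that $\partial c=z$. Then \eqref{eq:chain} gives $\|\beta\|_1\le\|z\|_1$, and we take the infimum over $z$.
\end{proof}

\begin{theorem}\label{thm:fill}
Let $M$ be a nonempty closed null-bordant manifold of dimension $n\ge7$. Then
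\[
\min_{\partial W=M}\|W,\partial W\|=\|M\|,
\]
and the minimum is attained by every connected filling with amenable fundamental group. For $3\le n\le6$, we have
\[
\frac{2n-1}{2n}\,\|M\|\le\inf_{\partial W=M}\|W,\partial W\|\le\|M\| .
\]
\end{theorem}

\begin{proof}
The lower bounds are Theorem \ref{thm:sharp} and Proposition \ref{pro:rough} with $d=n+1$. By Proposition \ref{pro:upper}, every connected filling with amenable fundamental group satisfies $\|W,\partial W\|\le\|M\|$.

It remains to see that such a filling exists. Start with any filling and make it connected by interior connected sums. Its fundamental group is generated by finitely many loops, which are freely homotopic to disjoint embedded circles in the interior. Their normal bundles are trivial because the filling is oriented. Since $n+1\ge4$, surgery on these circles yields a simply connected filling.
\end{proof}

For example, let $M$ be a null-bordant closed hyperbolic manifold of dimension $n\ge7$, such as the union of two oppositely oriented copies of a connected one. By Theorem \ref{thm:fill} and the proportionality theorem \cite{Gromov82,Thurston}, every simply connected filling $W$ has
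\[
\|W,\partial W\|=\|M\|=\frac{\operatorname{vol}(M)}{v_n}>0,
\]
where $v_n$ is the volume of the regular ideal $n$-simplex. This shows that the constant in \eqref{eq:main} is optimal in every dimension $d\ge8$.

\section{Discussions and Remarks}

Let $c_d$ be the largest constant such that $\|W,\partial W\|\ge c_d\|\partial W\|$ holds for all $d$-manifolds. Together with the value $c_3=\frac34$ from \eqref{eq:BFP}, our results give
\[
c_d=1\quad\text{for }d\ge8,\qquad\qquad \frac{2d-3}{2d-2}\le c_d\le1\quad\text{for }4\le d\le7 .
\]
We have not determined $c_4,\dots,c_7$, and we do not claim that the lower bounds are optimal there. In particular, we do not know the first dimension in which $c_d=1$.

Theorem \ref{thm:fill} has a simple geometric meaning. The cone over a fundamental cycle of $M$ uses one simplex for each simplex of that cycle, but it is usually not carried by a manifold. In dimension $d\ge8$, no filling does better than the cone over an efficient cycle, and every simply connected filling does equally well.

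The upper bound depends on real coefficients. If $M$ is null-bordant of dimension at least three and has a triangulation with $N$ top-dimensional simplices, then \eqref{eq:chain} extends the corresponding cycle to a real relative fundamental cycle of norm at most $N+\varepsilon$ in any simply connected filling. This gives no control over the triangulations of that filling, so it does not decide Gromov's linear conjecture for bounded geometry. Nor does it answer the question in \cite{LMR}, where the filling must be aspherical with $\pi_1$-injective boundary. The lower bound, however, applies in both settings. For instance, every triangulation of a manifold $W$ of dimension at least $8$ has at least $\|\partial W\|$ top-dimensional simplices.

\begin{thebibliography}{99}

\bibitem{Gromov82} M. Gromov, Volume and bounded cohomology, \emph{Publ. Math. IH\'ES} 56 (1982), 5--99.

\bibitem{Thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

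\bibitem{BFP} M. Bucher, R. Frigerio and C. Pagliantini, The simplicial volume of $3$-manifolds with boundary, \emph{J. Topol.} 8 (2015), 457--475.

\bibitem{Gromov96} M. Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in \emph{Functional Analysis on the Eve of the 21st Century, Vol. II}, Progr. Math. 132, Birkh\"auser, 1996, 1--213.

\bibitem{CDMW} G. R. Chambers, D. Dotterrer, F. Manin and S. Weinberger, Quantitative null-cobordism, \emph{J. Amer. Math. Soc.} 31 (2018), 1165--1203.

\bibitem{MW} F. Manin and S. Weinberger, Quantitative PL bordism, arXiv:2311.16389.

\bibitem{Lim} G. Lim, Quantitative asphericalization and Gromov's linear bordism problem, arXiv:2609.25116.

\bibitem{MTW} F. Manin, B. Tshishiku and S. Weinberger, Morse complexity of homology classes, arXiv:2607.20259.

\bibitem{LMR} C. L\"oh, M. Moraschini and G. Raptis, On the simplicial volume and the Euler characteristic of (aspherical) manifolds, arXiv:2109.08115.

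\bibitem{Capovilla} P. Capovilla, Aspherical $4$-manifolds with positive Euler characteristic and their geography, arXiv:2511.15577.

\bibitem{Gromov10} M. Gromov, Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry, \emph{Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{MeshulamWallach} R. Meshulam and N. Wallach, Homological connectivity of random $k$-dimensional complexes, \emph{Random Structures Algorithms} 34 (2009), 408--417.

\bibitem{Ivanov} N. V. Ivanov, Foundations of the theory of bounded cohomology, \emph{J. Soviet Math.} 37 (1987), 1090--1115.

\bibitem{MM} S. Matsumoto and S. Morita, Bounded cohomology of certain groups of homeomorphisms, \emph{Proc. Amer. Math. Soc.} 94 (1985), 539--544.

\bibitem{LLM} K. Li, C. L\"oh and M. Moraschini, Bounded acyclicity and relative simplicial volume, arXiv:2202.05606.

\bibitem{Zaslavsky} T. Zaslavsky, Biased graphs. I. Bias, balance, and gains, \emph{J. Combin. Theory Ser. B} 47 (1989), 32--52.

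\bibitem{Frigerio} R. Frigerio, \emph{Bounded Cohomology of Discrete Groups}, Math. Surveys Monogr. 227, Amer. Math. Soc., 2017.

\end{thebibliography}

\end{document}
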